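\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\CO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
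\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}

\begin{document}

\title[Transcendental regulators of infinite rank]{Transcendental regulators of infinite rank, torsion points, and $K3$ surfaces of Picard rank 20}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the transcendental regulator for $K_1$ has image of infinite rank on every $K3$ surface of Picard rank $20$, and on all but countably many complex projective $K3$ surfaces. This extends a non-triviality theorem of Chen, Doran, Kerr and Lewis to every lattice polarization, and answers their question about Picard rank $20$. The rank $20$ case follows from a linear independence theorem for the values of an iterated integral at the torsion points of an elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

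\section{Introduction}

This paper concerns the size of the image of the transcendental regulator for $K_1$ of a $K3$ surface. We first use translates of a single normal function to show that the image has infinite rank outside a countable set of surfaces (\S\ref{S2}). Such an argument says nothing about any one given surface, and in particular nothing about Picard rank $20$, where the problem is one of irrationality. The second part of the paper deals with this case. We construct explicit cycles from torsion points on elliptic curves (\S\ref{S3}), show by a Diophantine method that their regulators span an infinite-dimensional $\Q$-vector space (\S\ref{S4}), and apply this to $K3$ surfaces over $\Qb$ (\S\ref{S5}).

Let $X$ be a complex projective $K3$ surface. A class $\xi\in\CH^2(X,1;\Q)$ is represented by a rational combination of pairs $(D,f)$, with $D$ a smooth projective curve mapping to $X$ and $f\in\C(D)^\times$, whose divisors cancel on $X$. Put $T_f=f^{-1}[-\infty,0]$, oriented so that $\partial T_f=\dv f$. The corresponding combination $T_\xi$ is the boundary of a rational $2$-chain $\Gamma$ on $X$. Up to a normalizing constant, the \emph{transcendental regulator} is
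\begin{equation}\label{Phi}
\Phi_{2,1}:\CH^2(X,1;\Q)\longrightarrow\frac{H^{2,0}(X)^\vee}{H_2(X,\Q)},
\qquad \Phi_{2,1}(\xi)(\w)=\int_\Gamma\w
\end{equation}
(see \cite{KLM,CDKL}). It vanishes on decomposable classes and retains just one complex coordinate of the Abel-Jacobi map. By its \emph{rank} we mean the dimension over $\Q$ of its image.

Building on \cite{CL}, Chen, Doran, Kerr and Lewis proved that $\Phi_{2,1}\neq0$ for a very general polarized $K3$ surface. They obtained the same for a very general member of a \emph{general} family of dimension $20-\ell$ and Picard rank $\ell<20$ \cite[Theorem 1.1]{CDKL}, and asked whether $\Phi_{2,1}$ can be non-trivial when $\ell=20$. Our two main results are as follows.

\begin{thm}\label{TA}
There are at most countably many isomorphism classes of complex projective $K3$ surfaces on which $\Phi_{2,1}$ has finite rank.
\end{thm}

\begin{thm}\label{TB}
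On every $K3$ surface of Picard rank $20$, $\Phi_{2,1}$ has infinite rank.
\end{thm}

The restrictions on the family and on $\ell$ therefore disappear:

\begin{cor}
The regulator $\Phi_{2,1}$ has infinite rank on a very general member of any irreducible non-isotrivial family of projective $K3$ surfaces. The same holds for a very general $K3$ surface with any given lattice polarization, of any rank $1\le\ell\le20$.
\end{cor}

Theorem \ref{TB} is deduced from the next result, which covers for instance every $K3$ surface over $\Qb$ with an isotrivial elliptic fibration. We regard $\Qb$ as a subfield of $\C$.

\begin{thm}\label{TC}
Let $X$ be a $K3$ surface, $E$ an elliptic curve, $B$ a smooth projective curve, and $E\times B\dashrightarrow X$ a dominant rational map, all defined over $\Qb$. Then $\Phi_{2,1}$ has infinite rank on $X$.
\end{thm}

The regulators occurring in its proof are iterated integrals, and the arithmetic input is this:

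\begin{thm}\label{TD}
Let $E$ be an elliptic curve with invariant differential $dz\ne0$, let $\pi:C\to E$ be a non-constant morphism from a connected smooth projective curve, and let $\eta\in H^0(C,\Omega^1_C)$, all defined over $\Qb$. Assume that $\eta$ is not a multiple of $\pi^*dz$. On the universal cover $\tilde C$ choose holomorphic functions $w$ and $G$ with
\begin{equation}\label{G}
dw=\eta,\qquad dG=w\,\pi^*dz .
\end{equation}
Then the numbers $G(u)$, for $u\in\tilde C$ lying over torsion points of $E$, span an infinite-dimensional $\Q$-vector space. This remains true if finitely many torsion points are omitted.
\end{thm}

Most earlier work treats very general members of families. Collino \cite{Co} proved infinite generation of the indecomposables on a very general quartic. Sato \cite{Sa} used Picard-Fuchs operators to obtain rank at least $18$ on the Kummer surface of a very general product of elliptic curves, and Ma and Sato \cite{MS} gave explicit families of indecomposable cycles for $3\le\ell\le17$. Over number fields, cycles can be detected by reduction modulo primes, as in the work of Mildenhall \cite{Mi} and Spiess \cite{Sp}. That technique does not show that a membrane integral is irrational relative to the periods. We know of no earlier example with $\ell=20$ and $\Phi_{2,1}\ne0$.

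The proof of Theorem \ref{TA} takes as input the case $\ell=1$ of \cite[Theorem 1.1]{CDKL}, together with Buskin's theorem \cite{Bu} on Hodge isometries. The cycles of \S\ref{S3} combine rational curves with torsion points in a family of elliptic curves, a device familiar from the study of constant cycle curves by Huybrechts and Voisin \cite{Hu}. For Theorem \ref{TD} we use Laurent's interpolation determinants \cite{La} and a Shidlovsky-type zero estimate at several points in the style of Bertrand and Beukers \cite{BB}. These two tools were combined, for $E$-functions, by Bertrand \cite{Be}. The versions we need are proved in full below.

We expect the exceptional set in Theorem \ref{TA} to be empty, but do not prove this. Nor does our method decide the irrationality of any single prescribed number, such as the constant $\kappa$ attached to a Picard rank $20$ surface in \cite{CDKL}.

\section{Translates of normal functions}\label{S2}

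\subsection{Regulator values and correspondences}

The formula \eqref{Phi} makes sense on any smooth projective surface $Y$. For a holomorphic $2$-form $\w$ on $Y$, let
\[
\cP(Y,\w)\subset\C
\]
be the $\Q$-vector space of all the numbers $\int_\Gamma\w$ with $\partial\Gamma=T_\xi$ and $\xi\in\CH^2(Y,1;\Q)$. It contains the finite-dimensional space of periods of $\w$. So on a $K3$ surface $X$, with $\w\neq0$, the rank of $\Phi_{2,1}$ is infinite exactly when $\dim_\Q\cP(X,\w)=\infty$.

\begin{lemma}\label{Lcorr}
We have $\cP(Y,\w)=\cP(Y',\w')$ in each of the following cases:
\begin{enumerate}
\item $\w=\psi^*\w'$ for a dominant rational map $\psi:Y\dashrightarrow Y'$;
\item $Y$ and $Y'$ are projective $K3$ surfaces, and some Hodge isometry $H^2(Y',\Q)\to H^2(Y,\Q)$ takes $\w'$ to $\w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cycle class map to Deligne cohomology commutes with correspondences. Hence $\cP(Y,\w)\subset\cP(Y',\w')$ whenever $\w=Z^*\w'$ for some $Z\in\CH^2(Y\times Y')\otimes\Q$. In case (1), apply this to the graph of $\psi$, and to its transpose divided by $\deg\psi$. In case (2), use \cite[Theorem 1.1]{Bu}: every rational Hodge isometry between the second cohomology groups of projective $K3$ surfaces is induced by an algebraic correspondence.
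\end{proof}

\subsection{A normal function which is not a period}

Fix a primitive vector of square $2d>0$ in the $K3$ lattice, let $L$ be its orthogonal complement, and put
\[
\Omega=\{\w\in L_\C:\langle\w,\w\rangle=0,\ \langle\w,\bar\w\rangle>0\}.
\]
By the surjectivity of the period map and the Torelli theorem, each $\w\in\Omega$ is the class of a $2$-form on a marked projective $K3$ surface $X_\w$, whose isomorphism class is determined by $\w$. Write $\cP(\w)=\cP(X_\w,\w)$. Lemma \ref{Lcorr} shows that this is well defined and that
\begin{equation}\label{inv}
\cP(g\w)=\cP(\w)\qquad\text{for } g\in\SO(L_\Q).
\end{equation}

The next lemma is a form of the non-triviality of Picard-Fuchs operators in \cite[\S3]{CDKL}. We derive it by monodromy.

\begin{lemma}\label{LF}
There are a ball $\Delta\subset\PP\Omega$ and a holomorphic function $F$ on the cone over $\Delta$, homogeneous of degree one, such that $F(\w)\in\cP(\w)$ for all $\w$, and $F$ is not of the form $\langle\gamma,\cdot\rangle$ with $\gamma\in L_\C$.
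\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{CDKL}, a very general $K3$ surface $X$ of degree $2d$ carries a class $\xi$ with $\Phi_{2,1}(\xi)\neq0$. Spread $(X,\xi)$ out over a smooth connected variety. As $X$ is very general, the map from this base to the moduli stack is smooth at the given point. After cutting down and shrinking the base, we may take it to be \'etale. Pairing $\w$ with a local holomorphic lift of the normal function of $\xi$ gives $F$.

Suppose that $F=\langle\gamma,\cdot\rangle$. Continuation around a loop in the base changes $F$ by a rational period, and changes $\gamma$ to $g\gamma$, where $g$ is the monodromy of the loop. The cone over $\Delta$ spans $L_\C$, so $(g-1)\gamma\in L_\Q$ for every such $g$. The monodromy group has finite index in $\mathrm O(L)$, and hence has no nonzero invariant vector. It follows that $\gamma\in L_\Q$. But then $\Phi_{2,1}(\xi)=0$.
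\end{proof}

\subsection{Independence of translates}

\begin{prop}\label{Ptrans}
Let $\w_1,\dots,\w_r$ be pairwise non-proportional points of the cone over $\Delta$. Then the germs $F_i(g)=F(g\w_i)$ at the identity of $\SO(L_\C)$ are linearly independent over $\C$.
\end{prop}

\begin{proof}
The Lie algebra $\mathfrak g=\mathfrak{so}(L_\C)$ acts on germs by differentiating right translations. Let $\mathfrak p_i$ be the stabilizer of the line $\C\w_i$. The $\mathfrak p_i$ are distinct maximal parabolic subalgebras. By homogeneity, $\mathfrak p_i$ acts on $F_i\ne0$ through the same character as on $\w_i$. So $M_i=U(\mathfrak g)F_i$ is a highest weight module on which $\mathfrak p_i$ acts locally finitely. In particular it has finite length.

If there is a linear relation, we may assume that $M_1\subset M_2+\dots+M_r$. Each composition factor $M$ of $M_1$ then occurs in some $M_i$ with $i>1$. By a theorem of Fernando and Kac \cite{Fe}, the elements of $\mathfrak g$ acting locally finitely on a finitely generated $\mathfrak g$-module form a subalgebra. For $M$ this subalgebra contains $\mathfrak p_1$ and $\mathfrak p_i$, so it is $\mathfrak g$. The Poincar\'e-Birkhoff-Witt theorem now gives $\dim M<\infty$.

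Thus $M_1$ is a finite-dimensional highest weight module with the highest weight of $L_\C$. There is therefore an isomorphism $L_\C\to M_1$ sending $\w_1$ to $F_1$. Evaluation at the identity corresponds under it to a linear form $\langle\gamma,\cdot\rangle$, and $F(g\w_1)$ and $\langle\gamma,g\w_1\rangle$ have the same derivatives of all orders at $g=1$. As the points $g\w_1$ fill a neighborhood of $\w_1$ in $\Omega$, we get $F=\langle\gamma,\cdot\rangle$, contrary to Lemma \ref{LF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
It suffices to treat one degree $2d$. Choose a ball $\Delta'\Subset\Delta$, a neighborhood $O$ of the identity in $\SO(L_\R)$ with $O\Delta'\subset\Delta$, and a holomorphic section $u\mapsto\w(u)$ of the cone over $\Delta'$. Let $\mathcal V$ be the $\Q$-span of the functions
\[
u\mapsto F(g\w(u)),\qquad g\in O\cap\SO(L_\Q).
\]
This is a countable set of holomorphic functions on $\Delta'$. By \eqref{inv}, their values at $u$ lie in $\cP(\w(u))$.

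Suppose that $\cP(\w(u_0))$ is finite-dimensional. The subspace $\mathcal V_0$ of functions vanishing at $u_0$ then has finite codimension $r$ in $\mathcal V$. We claim that it has at most $r$ common zeros. Given $r+1$ of them, the evaluations at these points would be linearly dependent on $(\mathcal V/\mathcal V_0)\otimes\C$. This gives a nontrivial relation $\sum c_iF(g\w(u_i))=0$ for all rational $g\in O$. Since $\SO(L_\Q)$ is dense in $\SO(L_\R)$, the relation holds for all real, and hence all complex, $g$ near $1$. This contradicts Proposition \ref{Ptrans}.

Now choose finitely many elements of $\mathcal V_0$ whose common zero set has the smallest possible germ at $u_0$. Every element of $\mathcal V_0$ vanishes on that germ, and so on each irreducible component through $u_0$ of that zero set. By the claim, $u_0$ is an isolated point of it. The finite subsets of $\mathcal V$ have only countably many isolated common zeros in all, so there are only countably many such $u_0$.

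Finally, $\SO(L_\R)$ is transitive on $\PP\Omega$, so every orbit of the countable group $\SO(L_\Q)$ meets $\Delta'$. We conclude by \eqref{inv}.
\end{proof}

\section{Explicit $K_1$ classes from torsion points}\label{S3}

Let $E=\C/\Lambda$, and let $\psi:E\times B\dashrightarrow X$ be a dominant rational map to a $K3$ surface with $2$-form $\w\ne0$. Then $\psi^*\w=dz\wedge\eta_B$ for a holomorphic $1$-form $\eta_B\neq0$ on $B$. Let $(\pi,c):C\to E\times B$ be a map from a connected smooth projective curve, with $\pi$ and $c$ non-constant. Put $\eta=c^*\eta_B$, and define $G$ by \eqref{G}.

\begin{prop}\label{Pcyc}
Suppose that $\psi$ takes $\{0\}\times B$ and $C$ onto rational curves $R_0$ and $R$. Then there is a finite-dimensional $\Q$-subspace $W_0\subset\C$ such that
\[
G(u)\in\cP(X,\w)+W_0
\]
for all $u\in\tilde C$ lying over torsion points of $E$, finitely many torsion points excepted.
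\end{prop}

\begin{proof}
Choose a cofinite set $B^\circ\subset B$ such that $\psi$ is a morphism on $E\times B^\circ$ and contracts no fiber there. We use the letters $\pi,c$ also for the maps from $\tilde C$, and let $z:\tilde C\to\C$ lift $\pi$. Let $u_0,u_1\in\tilde C$ satisfy
\[
z_i:=z(u_i)\in\Lambda_\Q,\qquad b_i:=c(u_i)\in B^\circ .
\]
We keep $u_0$ fixed and let $u_1$ vary. A change in the constants of integration alters $G$ by an affine function of $z$, whose values on $\Lambda_\Q$ span a finite-dimensional space. We may thus assume that $w(u_0)=G(u_0)=0$.

Pick $N\ge1$ with $Nz_0,Nz_1\in\Lambda$, and functions $f_i$ on $E$ with $\dv f_i=N(z_i)-N(0)$. The maps $C\to R$ and $\{0\}\times B\to R_0$ factor through the normalizations $\tilde R\cong\tilde R_0\cong\PP^1$. Choose $g$ on $\tilde R$ with divisor the image of $(u_0)-(u_1)$, and $g_0$ on $\tilde R_0$ with divisor the image of $(b_1)-(b_0)$. Then
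\[
\xi=\tfrac1N(E\times\{b_1\},f_1)-\tfrac1N(E\times\{b_0\},f_0)+(\tilde R,g)+(\tilde R_0,g_0)
\]
defines a class in $\CH^2(X,1;\Q)$.

Since $\w$ vanishes on algebraic curves, we may compute modulo boundaries of $2$-chains supported on such curves; write $\equiv$ for this relation. For $\lambda\in\Lambda_\Q=H_1(E,\Q)$, let $[\lambda]_b$ be a cycle of class $\lambda$ on $E\times\{b\}$. Let $\sigma(u)$ be the image in $E\times\{c(u)\}$ of the segment from $0$ to $z(u)$. We have $\int_{T_{f_i}}dz=0$, because the trace of $dz$ under a map to $\PP^1$ is zero. Hence
\[
\tfrac1NT_{f_i}\equiv\sigma(u_i)-[z_i]_{b_i}.
\]
Take a path $\gamma$ from $u_0$ to $u_1$ lying over $B^\circ$. Let $\Gamma_1$ and $\Gamma_2$ be the chains swept out by $\sigma(u)$ and by $[z_1]_{c(u)}$ as $u$ runs along $\gamma$, with the parameter on $\gamma$ as first coordinate. As $\tilde R$ and $\tilde R_0$ are simply connected, $T_g$ and $T_{g_0}$ may be replaced by the images of $-\gamma$ and $\gamma$. Therefore
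\[
T_\xi\equiv\partial\psi_*(\Gamma_1-\Gamma_2)+\psi_*[z_0-z_1]_{b_0}.
\]
Because $H_1(X,\Q)=0$, the last term bounds a rational combination of two fixed $2$-chains. Let $W_0$ be spanned by the integrals of $\w$ over these two chains. The rest of the membrane contributes
\[
\int_{\Gamma_1-\Gamma_2}dz\wedge\eta_B=\int_\gamma(z_1-z)\,dw=\int_\gamma w\,dz=G(u_1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{TD}}\label{S4}

Assume, for a contradiction, that the values in question lie in a finite-dimensional $\Q$-vector space $W\subset\C$.

There are two difficulties. We know nothing about the heights of the resulting linear relations, and a relation at one torsion point need not persist at its Galois conjugates. To meet the second, we form so many functions out of $G$ that half of their linear combinations vanish at \emph{all} points of a given order in a small disk. To meet the first, we fix finitely many points and let the order of vanishing tend to infinity. Because the points are torsion, auxiliary functions of large degree can be used at little arithmetic cost.

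\subsection{A differential equation}

Choose a number field $K$ of definition and a model $y^2=x^3+a_4x+a_6$ of $E$ over $\CO_K$. We may take $dz=dx/2y$, and we write $E(\C)=\C/\Lambda$ and $\partial=d/dz$. After translating $\pi$ by a torsion point and enlarging $K$, the branch locus $S\subset E$ does not contain $0$. Let $\tilde S\subset\C$ be its preimage.

Put $e=\deg\pi$, and lift the $e$ local inverses of $\pi$ at $0$ to $\tilde C$. Composing with $G$ gives germs $G_1(z),\dots,G_e(z)$, whose second derivatives are the branches of the algebraic function $f=\eta/\pi^*dz$. Fix $r>0$ so small that the closed disk $|z|\le r$ embeds in $E\smallsetminus S$, and that
\begin{equation}\label{inW}
G_i(\zeta)\in W\qquad\text{for all }\zeta\in\Lambda_\Q\text{ with }0<|\zeta|\le r .
\end{equation}

A \emph{lasso} is a loop based at $0$ which follows a path to a small circle about a point of $\tilde S$, goes round the circle, and returns along the path. Lassos generate $\pi_1(\C\smallsetminus\tilde S,0)$.

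\begin{lemma}\label{Llasso}
For some $\nu\ge1$, continuation along some lasso changes the germ $H=\sum_iG_i^\nu$ into a germ $H^*\ne H$.
\end{lemma}

\begin{proof}
Otherwise all symmetric polynomials in the $G_i$ are single-valued on $\C\smallsetminus\tilde S$. Then $G_1$, and hence $w=G_1'$, has only finitely many branches there. A class in the kernel of $\pi_*:H_1(C,\Z)\to H_1(E,\Z)$ is represented by a loop, based on the first sheet, whose image in $E$ lifts to a loop in $\C\smallsetminus\tilde S$. Each circuit of this loop adds the corresponding period of $\eta$ to $w$, so that period is zero. Thus $[\eta]\in\pi^*H^1(E,\C)$. Being of type $(1,0)$, $\eta$ is a multiple of $\pi^*dz$, which was excluded.
\end{proof}

Fix such $\nu$ and $H$. Continuation along a loop in $E\smallsetminus S$ translates $z$, and permutes the $G_i$ up to affine functions of $z$. So the functions $z^\alpha G_i^\beta$ with $\alpha+\beta\le\nu$ span a local system $\cS$ on $E\smallsetminus S$, of rank $n_0$ say, which contains $H$. Its sections are bounded Puiseux series at the points of $S$. By the Wronskian formula, $\cS$ is the solution sheaf of a monic operator $\cD\in\C(E)[\partial]$ of order $n_0$.

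At an algebraic point $\zeta\notin S$, the space $\cS$ is spanned by the germs
\begin{equation}\label{span}
(z-\zeta)^\alpha G_{i,\zeta}^{\,\beta},\qquad\alpha+\beta\le\nu,
\end{equation}
where the $G_{i,\zeta}$ are the double primitives of the branches of $f$ normalized by $G_{i,\zeta}(\zeta)=G_{i,\zeta}'(\zeta)=0$. These germs have algebraic Taylor coefficients. So $\cD$ has coefficients in $\Qb(E)$, and after enlarging $K$, in $K(E)$.

\subsection{Denominators}

Let $t=-x/y$ be the parameter of the formal group. By translation we use it as the local parameter at every point of $E$. Recall from \cite[Ch.~IV]{Si} that $dz/dt\in1+t\CO_K[[t]]$, and that multiplication by an integer $j$ is given by a series $[j](t)\in t\CO_K[[t]]$.

Write $\Zb$ for the ring of algebraic integers, and call $\zeta\ne0$ \emph{integral} if $x(\zeta),y(\zeta)\in\Zb$. At such a point the addition formula shows that $x$ and $y$ expand in $\Zb[[t]]$. Nonzero torsion points whose order is not a prime power are integral \cite[VIII.7.1]{Si}.

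Put $d_\tau=\operatorname{lcm}(1,\dots,\tau)=\exp O(\tau)$. For $0\ne\beta\in\Zb$ and an integer $l\ge0$, let $\cR(\beta,l)$ be the space of series $\sum c_\tau t^\tau\in\Qb[[t]]$ for which the numbers $d_\tau^{\,l}\beta^\tau c_\tau$ have a common denominator. These spaces increase when $\beta$ is replaced by a multiple, and are stable under $t\mapsto[j](t)$. Moreover
\[
\cR(\beta,l)\,\cR(\beta,l')\subset\cR(\beta,l+l'),\quad
\partial\cR(\beta,0)\subset\cR(\beta,0),\quad
\int_0^t\cR(\beta,l)\,dz\subset\cR(\beta,l+1).
\]

\begin{lemma}\label{Lden}
There is a nonzero $\Theta\in\CO_K[x,y]$, vanishing on $S$ and at the singular points of $\cD$ other than $0$, with the following property. If $\zeta$ is integral and $\Theta(\zeta)\ne0$, then every solution of $\cD$ in $\Qb[[t]]$ at $\zeta$ lies in $\cR(\Theta(\zeta)^2,2\nu)$, and so do all its derivatives.
\end{lemma}

\begin{proof}
Choose $\Theta_0\in\CO_K[x,y]$, nonzero, so that the minimal polynomial $Q$ of $g=\Theta_0f$ over $K(E)$ has coefficients in $\CO_K[x,y]$. Let $\Theta$ be a multiple of $\Theta_0\operatorname{disc}Q$ with the required zeros.

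At $\zeta$ we have $Q=Q(t,g)\in\Zb[[t]][g]$. Let $g_0\in\Zb$ be a root of $Q(0,g)$, and put $\beta=Q_g(0,g_0)$, a divisor of $\Theta(\zeta)$. The series $\beta^{-2}Q(\beta^2t',g_0+\beta v)$ has integral coefficients and no constant term, and its coefficient of $v$ is $1$. It therefore has a root $v\in t'\Zb[[t']]$. Thus every branch of $g$ lies in $\cR(\Theta(\zeta)^2,0)$. So does $1/\Theta_0$, and hence so does every branch of $f$. Now apply the rules above to the germs \eqref{span}.
\end{proof}

\subsection{Linear relations at torsion points}

Let $J$ be a large integer. The constants $c_1,c_2$ and those implied by $O$, $\ll$ and $\asymp$ will be independent of $J$; we write $O_J$ when dependence on $J$ is allowed.

Let $\cJ$ be the set of primes in $[J/2,J]$, and let $\cA$ be the set of $9$-element subsets of $\cJ$. Put $\varrho=r/J$ and $U=\{|z|<\varrho\}$, which we also view as a subset of $E$. The functions
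\[
H_A(z)=\prod_{j\in A}H(jz),\qquad A\in\cA,
\]
are holomorphic near $\overline U$.

For each prime $p\in[J^5,2J^5]$, let $\Sigma_p$ be the set of points of exact order $2p$ on $E$. Let $\Sigma$ be the union of these sets. Then
\begin{equation}\label{count}
k:=|\cA|\asymp(J/\log J)^9,\qquad m:=|\Sigma|\asymp J^{15}/\log J,\qquad|\Sigma_p\cap U|\ll J^8.
\end{equation}
Set $\kappa=\pi/(2\operatorname{area}(\C/\Lambda))$. Since $p\varrho\gg J^4$, counting lattice points gives
\begin{equation}\label{mU}
|\Sigma\cap U|\sim m_U:=2\kappa\varrho^2m\asymp m/J^2,
\end{equation}
and shows that the points $\zeta/\varrho$, for $\zeta\in\Sigma\cap U$, become equidistributed in the unit disk as $J\to\infty$.

For $\zeta\in\Sigma$ and $j\in\cJ$, the point $j\zeta$ again has order $2p$. Thus $\zeta$ and $j\zeta$ are integral, and for $J$ large
\[
\Theta_\zeta:=\prod_{j\in\cJ}\Theta(j\zeta)^2
\]
is a nonzero algebraic integer.

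\begin{lemma}\label{Lind}
For $J$ large, the $H_A$ are linearly independent over $\C(E)$.
\end{lemma}

\begin{proof}
Let the lasso of Lemma \ref{Llasso} encircle $s_0\in\tilde S$. Only finitely many $\alpha\in[1/2,2]$ satisfy $\alpha s_0\in\tilde S$, and for $J$ large none of them is a ratio of two distinct primes of $\cJ$. So $s_0/j\notin\tilde S/j'$ for $j'\ne j$.

Scale the lasso by $1/j$, shrink its circle, and perturb its path to avoid all the sets $\tilde S/j'$. The resulting loop is contractible in $\C\smallsetminus\tilde S/j'$ for each $j'\ne j$. Continuation $g_j$ along it takes $H(jz)$ to $H^*(jz)$, and fixes $\C(E)$ and every branch of $H(j'z)$ for $j'\neq j$. Hence $\prod_{j\in A}(g_j-1)$ kills $H_{A'}$ for $A'\ne A$, and takes $H_A$ to $\prod_{j\in A}(H^*-H)(jz)\ne0$.
\end{proof}

Let $V$ be the $K(E)$-vector space of meromorphic functions on $U$ spanned by
\begin{equation}\label{gens}
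\prod_{j\in A}H^{(r_j)}(jz),\qquad A\in\cA,\quad0\le r_j<n_0 .
\end{equation}
It is stable under $\partial$, and its dimension $n$ satisfies $k\le n\le n_0^9k$.

For $\zeta\in\Sigma$, embed $K(E)$ in $\Qb((t))$ by expansion at $\zeta$. Given a $\partial$-stable subspace $V'\subset V$, let $\Sol_\zeta(V')$ be the $\Qb$-vector space of $K(E)$-linear maps $\phi:V'\to\Qb((t))$ commuting with $\partial$. An element $\sigma\in\Gal(\Qb/K)$ carries $\Sol_\zeta(V')$ to $\Sol_{\sigma\zeta}(V')$.

The differential module $V$ is a quotient of $\bigoplus_A\bigotimes_{j\in A}[j]^*V_\cD$, where $V_\cD$ is the module defined by $\cD$, and this sum has a full set of solutions at $\zeta$. Consequently $\dim\Sol_\zeta(V')=\dim V'$, and restriction maps between these spaces are surjective. It also follows that the value of any solution of $V$ on a generator \eqref{gens} is a linear combination of products
\begin{equation}\label{shape}
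\prod_{j\in A}\phi_j^{(r_j)}\circ[j],\qquad\phi_j\text{ a solution of }\cD.
\end{equation}
For $\phi\in\Sol_\zeta(V)$, these values lie in $\cR(\Theta_\zeta,18\nu)$ by Lemma \ref{Lden}.

If $\zeta\in\Sigma\cap U$, Laurent expansion at $\zeta$ is an element $\iota_\zeta\in\Sol_\zeta(V)\otimes\C$. It is injective on $V$. The following lemma is the only place where \eqref{inW} is used.

\begin{lemma}\label{Lrel}
Put $\eps=1/(4n_0^9)$. For $J$ large there are subspaces $Z_\zeta\subset\Sol_\zeta(V)$, for $\zeta\in\Sigma$, such that
\begin{enumerate}
\item $\sigma Z_\zeta=Z_{\sigma\zeta}$ for $\sigma\in\Gal(\Qb/K)$;
\item $\iota_\zeta\in Z_\zeta\otimes\C$ for $\zeta\in\Sigma\cap U$;
\item $\sum_{\zeta\in\Sigma}\dim Z_\zeta\le(1-\eps)nm$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\zeta\in\Sigma\cap U$, the numbers $H_A(\zeta)$ lie in the $\Q$-span of the products of $9\nu$ elements of $W$. This span has finite dimension, independent of $J$. By \eqref{count}, the space
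\[
I_p=\Big\{(\lambda_A)\in\Q^{\cA}:\sum_A\lambda_AH_A(\zeta)=0\text{ for all }\zeta\in\Sigma_p\cap U\Big\}
\]
has dimension $k-O(J^8)\ge k/2$. For \emph{every} $\zeta\in\Sigma_p$, define
\[
Z_\zeta=\Big\{\phi\in\Sol_\zeta(V):\sum_A\lambda_A\,\phi(H_A)\big|_{t=0}=0\text{ for all }(\lambda_A)\in I_p\Big\}.
\]
Properties (1) and (2) are immediate. Let $k_\zeta$ be the rank of the map $\phi\mapsto(\phi(H_A)|_{t=0})_A$. The codimension of $Z_\zeta$ is at least $k/2-(k-k_\zeta)$, so it remains to bound $\sum(k-k_\zeta)$. We do this by Fuchs' relation.

Using Lemma \ref{Lind}, complete the $H_A$ to a basis $\mathbf v$ of $V$ consisting of generators \eqref{gens}, and write $\partial\mathbf v=M\mathbf v$. At any point of $E$, the residue of the rational form $\operatorname{tr}(M)\,dz$ is the order of the determinant of a fundamental matrix. The entries of this matrix are combinations of products \eqref{shape}. They are therefore holomorphic outside the set $\bigcup_j[j]^{-1}S$, which has $O(J^3)$ points, and at those points they are Puiseux series of order at least $-9n_0$. At $\zeta\in\Sigma$, the determinant has order at least $k-k_\zeta$. The residue theorem gives
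\[
\sum_{\zeta\in\Sigma}(k-k_\zeta)\ll nJ^3.
\]
So the codimensions of the $Z_\zeta$ add up to at least $km/2-O(kJ^3)\ge km/4\ge\eps nm$.
\end{proof}

\subsection{A zero estimate}

For a nonzero $\partial$-stable subspace $V'\subset V$, let $Z_\zeta(V')$ be the image of $Z_\zeta$ in $\Sol_\zeta(V')$, and put
\[
\mu(V')=\frac1{\dim V'}\sum_{\zeta\in\Sigma}\dim Z_\zeta(V').
\]
Fix $V'$ for which $\mu=\mu(V')$ is minimal, and let $n'=\dim V'$. By Lemma \ref{Lrel} and the injectivity of $\iota_\zeta$,
\[
0<\mu\le(1-\eps)m .
\]
Fix a basis $e_1,\dots,e_{n'}$ of $V'$ consisting of $\CO_K[x,y]$-linear combinations of the generators \eqref{gens}. By Galois descent, we may also fix bases $\mathcal B_\zeta$ of the spaces $Z_\zeta(V')$ with $\sigma\mathcal B_\zeta=\mathcal B_{\sigma\zeta}$ for $\sigma\in\Gal(\Qb/K)$.

With $J$ and these choices fixed, we let an integer $a$ tend to infinity, subject to
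\[
a\zeta=\zeta\quad\text{in }E,\text{ for all }\zeta\in\Sigma .
\]
The notation $o(\cdot)$ refers to this limit, and no implied constant depends on $a$. Consider the $N=2a^3$ functions
\begin{equation}\label{aux}
x^\alpha y^\beta(x\circ[a])^i,\qquad0\le\alpha<a^2,\quad\beta\in\{0,1\},\quad0\le i<a .
\end{equation}
They are linearly independent over $K$, since the $x^\alpha y^\beta$ form a basis of $K(E)$ over $K(x\circ[a])$. Their poles are bounded by the divisor
\[
D=2(a-1)[a]^*(0)+(2a^2+1)(0),
\]
which has degree $N+1$ and is supported on $a^2$ points. As $a\zeta=\zeta$, they all expand in $\Zb[[t]]$ at every $\zeta\in\Sigma$. Let $\mathcal E\subset V'$ be the $K$-vector space whose basis consists of the $n'N$ products of a function \eqref{aux} with some $e_l$.

\begin{lemma}\label{Lzero}
There is an integer $s$ with $N\le\mu s\le N+O_J(a^2)$ such that no nonzero $P\in\mathcal E$ satisfies $\phi(P)\equiv0\bmod t^s$ for all $\zeta\in\Sigma$ and all $\phi\in Z_\zeta(V')$.
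\end{lemma}

\begin{proof}
Suppose that $P\ne0$ satisfies these congruences for some $s$. It is enough to show that $\mu s\le N+O_J(a^2)$. Let $V''\subset V'$ be the $K(E)$-span of $P$ and its derivatives, and put $h=\dim V''$. Then
\[
\mathcal W=P\wedge\partial P\wedge\dots\wedge\partial^{h-1}P\ne0 .
\]
In the basis of $\bigwedge^hV'$ given by the $e_l$, each coordinate of $\mathcal W$ is a rational function with at most $hN+O_J(a^2)$ poles, counted with multiplicity.

Fix $\zeta\in\Sigma$, and put $h_\zeta=\dim Z_\zeta(V'')$. Choose a basis $\phi_1,\dots,\phi_{n'}$ of $\Sol_\zeta(V')$ whose first $h_\zeta$ members lie in $Z_\zeta(V')$ and whose last $n'-h$ members vanish on $V''$. In the coordinates given by the $\phi_i$, the only nonzero coordinate of $\mathcal W$ is the Wronskian of $\phi_1(P),\dots,\phi_h(P)$. It has order at least $h_\zeta(s-h)$.

The order of the pole of the inverse of the matrix $(\phi_i(e_l))$ does not depend on the choice of basis $(\phi_i)$, so it is $O_J(1)$. Hence each coordinate of $\mathcal W$ in the basis given by the $e_l$ has order at least $h_\zeta s-O_J(1)$ at $\zeta$. Counting the zeros and poles of a nonzero coordinate, we obtain
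\[
h\,\mu(V'')\,s\le hN+O_J(a^2).
\]
Since $\mu(V'')\ge\mu$, the lemma follows.
\end{proof}

Fix this $s$ for each $a$. Note that $a^2=o(s)$ and that
\begin{equation}\label{Nms}
N\le(1-\eps)ms .
\end{equation}

\subsection{The determinant}

Let $\cM$ be the matrix whose columns are indexed by the basis elements $P$ of $\mathcal E$, and whose rows are indexed by the triples $(\zeta,\phi,\tau)$ with $\zeta\in\Sigma$, $\phi\in\mathcal B_\zeta$ and $0\le\tau<s$. Its entries are
\[
c\,d_s^{18\nu}\,\Theta_\zeta^{\,s}\times\big(\text{coefficient of }t^\tau\text{ in }\phi(P)\big).
\]
Since $\phi(e_l)\in\cR(\Theta_\zeta,18\nu)$, we can choose the positive integer $c$, independently of $a$, so that all entries are algebraic integers. There are $n'N\le nms$ columns and $n'\mu s=n'N+o(s)$ rows.

The group $\Gal(\Qb/K)$ permutes the rows, so the kernel of $\cM$ is defined over $K$. By Lemma \ref{Lzero} it is zero. Order the rows so that $\tau$ is nondecreasing, and keep each row which is not a combination of earlier ones. The rows kept give a maximal minor
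\[
0\ne\delta\in\Zb .
\]

\begin{lemma}\label{Lall}
There is a constant $c_2$ such that, with $\mathsf B=\exp(c_2sJ\log J)$ and $a$ large,
\[
|\sigma\delta|\le\mathsf B^{\,n'N}\qquad\text{for all }\sigma\in\Gal(\Qb/\Q).
\]
\end{lemma}

\begin{proof}
We give the argument for $\sigma=1$. It uses only the algebraic data, so it applies equally to their conjugates under $\sigma$. The constants are uniform because $E$, $\cD$ and $\Theta$ have only finitely many conjugates.

Represent the points of $\Sigma$ in a fixed bounded fundamental domain containing the disk $|z|\le r$. Let $\theta$ be an entire function with simple zeros exactly on $\Lambda$, such that $|\theta(z)|\exp(-\kappa|z|^2)$ is $\Lambda$-periodic. (Take the Weierstrass sigma function times a suitable factor $\exp(\text{const}\cdot z^2)$.) Put
\[
\Psi(z)=\theta(az)^{2a}\,\theta(z)^b,
\]
where $b=2a^2+O_J(1)$ is large enough to clear the pole at $0$ of each $x^\alpha y^\beta$ times each coefficient of the $e_l$. For every basis element $P$, the product $\Psi P$ is then a combination of the generators \eqref{gens} with entire coefficients. On bounded sets these coefficients are bounded by
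\begin{equation}\label{growth}
\exp\big(\kappa N|z|^2+o(s)\big),
\end{equation}
because $|\theta|^2\max(1,|x|)\exp(-2\kappa|z|^2)$ is bounded on $\C$. Also $a\zeta\equiv\zeta\not\equiv0\bmod\Lambda$ for $\zeta\in\Sigma$, so
\begin{equation}\label{Psi}
|\Psi(\zeta)|=\exp\big(\kappa N|\zeta|^2+o(s)\big).
\end{equation}

Define a complex matrix $\cN$ in the same way as $\cM$, with $\phi(P)$ replaced by $\Psi(\zeta)^{-1}\Psi\,\phi(P)$. This adds to each row a combination of rows with smaller $\tau$, and hence a combination of earlier rows that were kept. So the corresponding minor of $\cN$ is still $\delta$.

The point $j\zeta$ is at distance $\gg J^{-5}$ from $0$ in $E$, so $|\Theta(j\zeta)|\le J^{O(1)}$. As $\Theta$ is Lipschitz near its zeros, the distance from $j\zeta$ to the singular points of $\cD$ is at least $J^{-O(1)}|\Theta(j\zeta)|$. For a large enough constant $c_1$, the radius
\[
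\rho_\zeta=J^{-c_1J}\,|\Theta_\zeta|
\]
is therefore at most $1/m$, and all the series \eqref{shape} at $\zeta$ converge on a neighborhood of the disk $|t|\le\rho_\zeta$.

On this disk $|z|^2-|\zeta|^2=O(1/m)$. By \eqref{Nms}, \eqref{growth} and \eqref{Psi}, the function $\Psi(\zeta)^{-1}\Psi\,\phi(P)$ is bounded there by $\exp O(s)$ once $a$ is large. Cauchy's inequality now bounds the entries of $\cN$ by
\begin{equation}\label{Cauchy}
c\,d_s^{18\nu}\,|\Theta_\zeta|^s\rho_\zeta^{-s}\exp O(s)\le J^{c_1Js}\exp O(s).
\end{equation}
With $c_2=c_1+1$ and $J$ large, the operator norm of $\cN$ is thus at most $\mathsf B$ for all large $a$. The lemma follows.
\end{proof}

\subsection{Small singular values}

We now improve this bound at the embeddings which fix $K$. The reason is that, by \eqref{Nms}, we impose more zeros in $U$ than the growth \eqref{growth} can pay for.

\begin{lemma}\label{Lsmall}
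There is a constant $\lambda>0$, independent of $J$, such that for $J$ large and then $a$ large,
\[
|\sigma\delta|\le\mathsf B^{\,n'N}\exp\big(-\tfrac18\eps\lambda^2m_U^2s^2\big)\qquad\text{for all }\sigma\in\Gal(\Qb/K).
\]
\end{lemma}

\begin{proof}
For these $\sigma$, the matrix $\sigma\cM$ is $\cM$ with its rows permuted, and the permutation preserves $\tau$. So $\sigma\delta$ is, up to sign, a maximal minor of the matrix $\cN$ constructed above for $\sigma=1$. It is thus enough to bound the product of the $n'N$ singular values of $\cN$.

The mean of $\log|v|$ over the unit disk is $-1/2$. Choose $\lambda\in(0,1/4)$, depending only on $\eps$, so that
\[
\frac1\pi\int_{\lambda\le|v|<1}\log\min(1,|v|+2\lambda)\,dA(v)<-\frac12+\frac\eps4 .
\]
Split $\Sigma\cap U$ into $\Sigma_{\rm in}$, where $|\zeta|<\lambda\varrho$, and its complement $\Sigma_{\rm out}$. For $J$ large, equidistribution gives $|\Sigma_{\rm in}|\ge\frac23\lambda^2m_U$ and
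\begin{equation}\label{sum}
\sum_{\zeta\in\Sigma_{\rm out}}\log\min(1,|\zeta|/\varrho+2\lambda)\le\Big(-\frac12+\frac\eps4\Big)m_U .
\end{equation}

For $\zeta\in\Sigma_{\rm in}$, fix a complement $Z'_\zeta$ to the line $\C\iota_\zeta$ in $Z_\zeta(V')\otimes\C$, independently of $a$. For the other $\zeta\in\Sigma$, put $Z'_\zeta=Z_\zeta(V')\otimes\C$. Let $\mathcal K\subset\mathcal E\otimes_K\C=\C^{n'N}$ be the subspace defined by
\[
\phi(P)\equiv0\bmod t^s\qquad(\zeta\in\Sigma,\ \phi\in Z'_\zeta).
\]
These are $n'\mu s-s|\Sigma_{\rm in}|$ linear conditions, so
\begin{equation}\label{dimK}
\dim\mathcal K\ge s|\Sigma_{\rm in}|-o(s)\ge\tfrac12\lambda^2m_Us .
\end{equation}

Let $P\in\mathcal K$ be a unit vector, and regard it as a meromorphic function near $\overline U$. Then $\Psi P$ is holomorphic there. By \eqref{growth}, \eqref{Nms} and \eqref{mU},
\[
\log|\Psi P|\le\kappa N\varrho^2+o(s)\le\tfrac12(1-\eps)m_Us+o(s)\qquad\text{on }\overline U .
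\]
By Lemma \ref{Lrel}(2), $\Psi P$ vanishes to order at least $s$ at each $\zeta\in\Sigma_{\rm out}$. On $|z|\le2\lambda\varrho$, the Blaschke factor of $U$ at $\zeta$ has modulus at most $\min(1,|\zeta|/\varrho+2\lambda)$. The maximum principle and \eqref{sum} give
\begin{equation}\label{tiny}
\log|\Psi P|\le-\tfrac14\eps m_Us+o(s)\qquad\text{on }|z|\le2\lambda\varrho .
\end{equation}

The coordinates of $\cN P$ vanish unless $\zeta\in\Sigma_{\rm in}$. For such $\zeta$ and $\phi\in\mathcal B_\zeta$, we have $\phi(P)\equiv\alpha_\phi\,\iota_\zeta(P)\bmod t^s$, with $\alpha_\phi\in\C$ independent of $a$ and $P$. The disk $|t|\le\rho_\zeta$ about $\zeta$ lies in $|z|\le2\lambda\varrho$, and $|\Psi(\zeta)|\ge\exp(-o(s))$. Using \eqref{tiny} in Cauchy's inequality, as in \eqref{Cauchy}, we find that
\[
\|\cN P\|\le\mathsf B\exp\big(-\tfrac14\eps m_Us\big).
\]
So at least $\dim\mathcal K$ singular values of $\cN$ satisfy this bound, and the others are at most $\mathsf B$. The lemma follows from \eqref{dimK}.
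\end{proof}

\begin{proof}[End of the proof of Theorem \ref{TD}]
Take a number field containing $K$ and $\delta$. The norm of $\delta$ from this field to $\Q$ has absolute value at least $1$, and a proportion $1/[K:\Q]$ of its embeddings fix $K$. Lemmas \ref{Lall} and \ref{Lsmall} therefore give
\[
\tfrac18\eps\lambda^2m_U^2s^2\le[K:\Q]\,n'N\log\mathsf B\le[K:\Q]\,c_2\,nm\,s^2J\log J .
\]
By \eqref{mU}, this says that $m/J^4\ll nJ\log J$. But \eqref{count} shows that the left side is $\asymp J^{11}/\log J$, while the right side is $\ll J^{10}$. For $J$ large this is a contradiction.
\end{proof}

\section{$K3$ surfaces over $\Qb$ and Picard rank 20}\label{S5}

\subsection{Kummer surfaces of products}

\begin{prop}\label{PKm}
For any elliptic curves $E,E'$ over $\Qb$, the space $\cP(E\times E',dz\wedge dz')$ is infinite-dimensional, and $\Phi_{2,1}$ has infinite rank on $\Km(E\times E')$.
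\end{prop}

\begin{proof}
The two assertions are equivalent by Lemma \ref{Lcorr}(1). We use a classical genus two curve; such curves also underlie the cycles of \cite{Sp}.

Identify $E/\pm1$ and $E'/\pm1$ with $\PP^1$ over $\Qb$ so that the two branch loci have exactly three points in common. This is possible because the cross-ratio of four distinct points takes at least two values when they are reordered. Let $C$ be the normalization of $E\times_{\PP^1}E'$, a connected $(\Z/2)^2$-cover of $\PP^1$. Its quotient by $(-1,-1)$ is a double cover of $\PP^1$ with two branch points. So the image of $C$ in $\Km(E\times E')$ is a rational curve, as is the image of $\{0\}\times E'$.

The pullbacks of $dz$ and $dz'$ to $C$ belong to different characters of $(\Z/2)^2$, so they are not proportional. Proposition \ref{Pcyc} and Theorem \ref{TD} now apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
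By Shioda and Inose \cite{SI}, a $K3$ surface of Picard rank $20$ has a rational map of degree two onto $\Km(E\times E')$, for some elliptic curves $E,E'$ with complex multiplication. These curves are defined over $\Qb$. Apply Proposition \ref{PKm} and Lemma \ref{Lcorr}(1).
\end{proof}

The same argument applies to each $H\oplus E_8\oplus E_8$-polarized surface $\mathrm X_{a,b}$ of \cite{CDKL} with $a,b\in\Qb$, since it too maps with degree two onto the Kummer surface of a product of elliptic curves over $\Qb$.

\subsection{Proof of Theorem \ref{TC}}

Let $\psi:E\times B\dashrightarrow X$ be the given map. Choose $\w$ over $\Qb$, and write $\psi^*\w=dz\wedge\eta_B$.

Every projective $K3$ surface over an algebraically closed field of characteristic zero contains integral rational curves of unbounded degree \cite[Theorem A]{CGL}. Resolve the indeterminacy of $\psi$. The images of the exceptional curves, and of the fibers of the two projections of $E\times B$, have bounded degree. Hence there is a curve $(\pi,c):C\to E\times B$ over $\Qb$, with $\pi$ and $c$ non-constant, whose image in $X$ is a rational curve.

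Replace $B$ by this $C$, and $\psi$ by $(z,u)\mapsto\psi(z+\pi(u),c(u))$. We may then assume that $\{0\}\times B$ maps onto a rational curve. Choose a curve $(\pi,c):C\to E\times B$ as before for the new map $\psi$.

If $c^*\eta_B$ is not a multiple of $\pi^*dz$, we conclude by Proposition \ref{Pcyc} and Theorem \ref{TD}. Otherwise $c^*\eta_B=\alpha\,\pi^*dz$ for some $\alpha\neq0$. Taking traces gives $\deg(c)\,\eta_B=\alpha\,h^*dz$, where $h:B\to E$ sends $b$ to the sum of the divisor $\pi_*c^*b$. So $h$ is non-constant, and $\psi^*\w$ is a nonzero multiple of the pullback of $dz\wedge dz'$ under $\mathrm{id}\times h:E\times B\to E\times E$. Lemma \ref{Lcorr}(1) and Proposition \ref{PKm} finish the proof. \qed

\subsection{The remaining surfaces}

The argument of \S\ref{S4} needs the surface to be defined over $\Qb$. It also needs the maps $[j]$, which preserve the torsion points and turn one function into many. For a non-isotrivial family of elliptic curves we have no substitute for these maps, and so the following remains open.

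\begin{q}
Does $\Phi_{2,1}$ have infinite rank on every complex projective $K3$ surface?
\end{q}

\end{document}
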